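\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\rem}{\medskip\noindent{\bf Remark. }}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}

\begin{document}

\title{The degree profile of uniform spanning trees in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level sizes of the uniform spanning tree of a high-dimensional vertex-transitive graph, such as a torus of dimension at least five, a hypercube or a transitive expander. We prove that the normalized profile converges to Brownian excursion local time, in the uniform topology and with all moments. The same holds if only the nodes with a given degree, or with any given finite neighbourhood, are counted. As consequences we obtain the limit law and the moments of the width, a local limit theorem for the length of loop-erased random walk, and the joint behaviour of two degrees in one level.
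\end{abstract}

\maketitle

\section{Introduction}

The profile of a rooted tree records, for every $k$, how many nodes lie at distance $k$ from the root. For random labelled trees it was studied by Stepanov \cite{St}. Aldous \cite{Al} conjectured that the normalized profile of a conditioned Galton--Watson tree converges, as a process, to the local time of a Brownian excursion. This was proved by Drmota and Gittenberger \cite{DG97}; see also Pitman \cite{Pi} and Kersting \cite{Ke}. The moments of the width, which is the maximum of the profile, were found in \cite{DG04}, and P\'olya trees were treated in \cite{DG10}.

A finer question is where the occurrences of a given pattern are located. Their total number is well understood \cite{CDKK}. Their distribution over the levels was determined for the simplest pattern, a node of degree $d$, by Drmota \cite{Dr} for Galton--Watson trees and by Gittenberger and Kraus \cite{GK} for P\'olya trees. The limit is again a multiple of the local time, and it is shown in \cite{GK} that the counts of two degrees in one level are asymptotically perfectly correlated.

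These theorems rest on an exact description of the tree, by a functional equation or by a coding with a one-dimensional random walk. The theory of continuum trees reaches many more models. But, as is stressed in \cite{GK}, it does not give the profile, and in general it does not give moments. A scaling limit sees only averages over order $\sqrt n$ levels, and it does not see degrees at all. So it is natural to ask whether the local time is a universal limit for profiles, or a feature of the solvable models.

The standard test case is the uniform spanning tree of a large graph. On the complete graph it is a random labelled tree. On a torus or a hypercube its branches interact, and neither kind of description is available. Benjamini and Kozma \cite{BK} showed that typical distances on a torus with $n$ vertices and dimension at least five are of order $\sqrt n$. Peres and Revelle \cite{PR} proved that the distances between finitely many random vertices converge to those of the continuum random tree, for a wide class of transitive graphs. Michaeli, Nachmias and Shalev \cite{MNS} found the order of the diameter. Archer, Nachmias and Shalev \cite{ANS} proved convergence in the Gromov--Hausdorff--Prokhorov sense, and with it the limit laws of height and diameter. On the local side, Nachmias and Peres \cite{NP} identified the frequencies of patterns when the degree of the graph is large. To our knowledge, nothing comparable was known for single levels, and not even the order of the width had been determined.

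In this paper we prove the local time limit for these spanning trees, simultaneously for the profile and for all pattern profiles, and including all moments. In particular, every pattern occurs in all macroscopic levels at once with its overall frequency.

\subsection*{Plan of the paper}
Section~\ref{sec:2} states the results and describes the method. We reveal the tree by joining uniformly random vertices to the root one after another, and we follow the conditional expectation of a level size. This is a martingale, and it can be written as a sum of determinants of Green's functions.

Section~\ref{sec:3} contains a priori bounds for such sums. They show that a new branch changes the martingale by at most a constant times its length. Section~\ref{sec:4} shows that these lengths decay polynomially. It then remains to prove that the conditional expectation is a regular function of the level, down to single levels. This is done in Section~\ref{sec:6}, by means of a renewal theorem for the length of loop-erased random walk which is proved in Section~\ref{sec:5}. Tightness and the limit theorem follow in Section~\ref{sec:7}. The last section deals with patterns and with two degrees.

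\section{Results and Notation}\label{sec:2}

\subsection{Preliminaries}

Let $G=G_n$ be a connected, simple, vertex-transitive graph with $n$ vertices, degree $D=D_n$ and root $o$. Here $n\to\infty$ along some sequence. Let $X$ be the lazy random walk on $G$, which stays put with probability $1/2$. Denote its transition matrix by $P$ and set $p_t=P^t$. We assume throughout that there are constants $\theta\ge1$ and $0<\eps\le1$, independent of $n$, with
\begin{equation}\label{hyp}
p_t(o,o)\le \frac1n+\frac{\theta}{t^{2+\eps}}\qquad(t\ge1).
\end{equation}
This says that $G$ has dimension greater than four. It holds for tori of any fixed dimension at least five, for hypercubes, and for transitive expanders of arbitrary degrees, including complete graphs.

Let $\T$ be a uniform spanning tree of $G$, rooted at $o$. Condition \eqref{hyp} implies that $\sum_{t\le\sqrt n}(t+1)p_t(o,o)$ is bounded and that the uniform mixing time is $O(n^{1/2-c})$ for some $c>0$; see \eqref{mix} below. These are the hypotheses of the following theorem.

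\begin{thmA}[{\cite{PR}, \cite[Theorems 1.5 and 1.7]{ANS}}]
There are numbers $\beta_n$, bounded away from $0$ and $\infty$, with the following property. The rooted tree $\T$, with distances divided by $\beta_n\sqrt n$ and with the uniform measure, converges weakly in the pointed Gromov--Hausdorff--Prokhorov topology to the continuum tree coded by $2e$, where $e$ is a standard Brownian excursion.
\end{thmA}

For tori $\beta_n$ can be taken to depend only on the dimension, and for hypercubes one can take $\beta_n=1$ \cite{PR}. We use Theorem~A only at the end, to identify the limit.

\rem For graphs of bounded degree, \eqref{hyp} is equivalent to the hypotheses of \cite{PR,ANS}. Indeed, their mixing assumption and the Varopoulos--Carne bound \cite[Chapter 13]{LP} show that the diameter is at most $n^{1/u}$ for some $u>4$. By Tessera and Tointon \cite{TT}, every set $A$ with $|A|\le n/2$ then has at least $c|A|^{1-1/u}$ outer neighbours, and \cite{MP} turns this into \eqref{hyp}. For unbounded degrees we do not claim the equivalence. The four-dimensional torus is not covered.

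\subsection{Main results}

Let $\hgt(v)$ be the distance from $o$ to $v$ in $\T$, and let $L_n(k)$ be the number of nodes with $\hgt(v)=k$. Extend $L_n$ by linear interpolation and put
\[
l_n(t)=\frac{\beta_n}{\sqrt n}\,L_n(t\beta_n\sqrt n).
\]
Let $l(t)$ be the total local time of $e$ at level $t$. We write $C_0[0,\infty)$ for the space of continuous functions vanishing at infinity, with the supremum norm, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

\begin{thm}\label{thm:1}
In $C_0[0,\infty)$, and jointly with the convergence in Theorem~A, we have
\[
(l_n(t))_{t\ge0}\stackrel{w}{\to}\Big(\frac12\,l\Big(\frac t2\Big)\Big)_{t\ge0}.
\]
Moreover, $\sup_n\|\sup_tl_n(t)\|_p<\infty$ for all $p<\infty$. Hence the expectations of all continuous functionals of polynomial growth converge.
\end{thm}

Let $\bt$ be a finite rooted tree of height at most $r$. Denote by $L_n^{(r,\bt)}(k)$ the number of nodes in level $k$ whose ball of radius $r$ in $\T$, rooted at its centre, is isomorphic to $\bt$. Let $\pi_n(r,\bt)$ be the probability that a fixed vertex has this ball. When $r=1$ and $\bt$ is a star with $d$ edges, we obtain the degree profile $L_n^{(d)}(k)$ and the probability $\pi_n(d)$ of degree $d$.

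\begin{thm}\label{thm:2}
For all $r$, $\bt$ and $p<\infty$,
\[
\Big\|\max_{k\ge0}\big|L_n^{(r,\bt)}(k)-\pi_n(r,\bt)L_n(k)\big|\Big\|_p=o(\sqrt n).
\]
If $D_n$ is bounded, the left-hand side is $O(n^{1/2-c})$ for some $c>0$.
\end{thm}

\rem Thus any finite family of pattern profiles with convergent frequencies converges jointly, and with all moments, to multiples of one and the same local time. On the hypercube, for example, $\pi_n(d)\to 1/(\mathrm e\,(d-1)!)$ by \cite{NP}, so that
\[
\Big(\frac1{\sqrt n}L_n^{(d)}(t\sqrt n)\Big)_{t\ge0}\stackrel{w}{\to}\Big(\frac{l(t/2)}{2\mathrm e\,(d-1)!}\Big)_{t\ge0}.
\]

Most of the work goes into the following estimate, which implies tightness.

\begin{thm}\label{thm:3}
There is an $\alpha>0$ such that for every $p<\infty$ and all integers $k,h\ge0$,
\[
\|L_n(k)\|_p\le C_p\sqrt n,\qquad \|L_n(k+h)-L_n(k)\|_p\le C_p\sqrt n\,\Big(\frac h{\sqrt n}\Big)^{\alpha}.
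\]
\end{thm}

We note two consequences of Theorem~\ref{thm:1}. The second is the local form of the limit law of Peres and Revelle for the length of loop-erased random walk.

\begin{cor}\label{cor:1}
\emph{(a)} The normalized width $\beta_nn^{-1/2}\max_kL_n(k)$ converges to $\max e$, weakly and with all moments. In particular, $\E\max_kL_n(k)\sim\beta_n^{-1}\sqrt{\pi n/2}$.

\emph{(b)} Let $\mathcal L_n$ be the length of the loop-erased random walk from a uniform vertex to $o$. Then, uniformly in $k\ge0$,
\[
\PP(\mathcal L_n=k)=\frac{k}{\beta_n^2n}\exp\Big(-\frac{k^2}{2\beta_n^2n}\Big)+o\Big(\frac1{\sqrt n}\Big).
\]
\end{cor}

For two degrees in the same level we get the analogue of the correlation theorem of \cite{GK}, although without the exact speed of convergence.

\begin{cor}\label{cor:2}
Let $k\sim t\beta_n\sqrt n$ with $t>0$. For fixed $d_1,d_2$,
\[
\operatorname{Cov}\big(L_n^{(d_1)}(k),L_n^{(d_2)}(k)\big)=\frac{\pi_n(d_1)\pi_n(d_2)}{\beta_n^2}\Big(\mathrm e^{-t^2/2}-\mathrm e^{-2t^2}-t^2\mathrm e^{-t^2}\Big)n+o(n).
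\]
If $\pi_n(d_1)$ and $\pi_n(d_2)$ are bounded away from zero, the correlation coefficient tends to $1$.
\end{cor}

\subsection{Description of the problem with Green's functions}

Let $\tau_A\ge0$ be the hitting time of a vertex set $A$. For $0\le q\le1/2$ let $\zeta$ be a lifetime, independent of $X$, with $\PP(\zeta\ge t)=(1-q)^t$. Put
\[
\G_A^q(x,y)=\sum_{t\ge0}(1-q)^t\,\PP_x(X_t=y,\ t<\tau_A).
\]
The indices $q=0$ and $A=\emptyset$, which never occur together, are omitted. The weight of a set $\xi=\{\xi_1,\dots,\xi_m\}$ is
\begin{equation}\label{weight}
w_A^q(\xi)=\Big(\frac{1-q}{2D}\Big)^m\det\big(\G_A^q(\xi_i,\xi_j)\big)_{i,j}=\prod_{i=1}^m\frac{1-q}{2D}\,\G^q_{A\cup\{\xi_1,\dots,\xi_{i-1}\}}(\xi_i,\xi_i).
\end{equation}
It vanishes if $\xi$ meets $A$, and it is nonincreasing in $A$ and in $q$. For disjoint sets,
\begin{equation}\label{mult}
w_A^q(\xi\cup\xi')=w_A^q(\xi)\,w^q_{A\cup\xi}(\xi').
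\end{equation}
If $\xi$ is a self-avoiding path starting at $x$, or a subtree of $G$ rooted at $x$, we write $W_A^q(\xi)=w^q_{A\cup\{x\}}(\xi\setminus\{x\})$.

Let $\Lambda_t=\LE(X[0,t])$ be the chronological loop erasure and $Z_t$ its number of steps. The classical last-exit decomposition \cite[Chapter 9]{LL} gives, for a path $\xi$ from $x$,
\begin{equation}\label{lerw}
W_A^q(\xi)=\sum_{t\ge0}(1-q)^t\,\PP_x\big(X[1,t]\cap(A\cup\{x\})=\emptyset,\ \Lambda_t=\xi\big).
\end{equation}
The letters $S,S'$ always denote subtrees of $G$ containing $o$. For $S\subset S'$, the matrix-tree theorem and Jacobi's identity for complementary minors give
\begin{equation}\label{mtt}
\PP(S'\subset\T\mid S\subset\T)=w_S(S'\setminus S).
\end{equation}

We shall count patterns through embeddings, that is, injective graph homomorphisms. Let $\bt$ be a rooted tree with $|\bt|$ edges. Let $\bt_k$ be obtained by attaching to its root a path of length $k$, the stem, whose other end is the new root. Let $Y^\bt(k)$ be the number of root-preserving embeddings of $\bt_k$ in $\T$, and set
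\[
\Phi_S^\bt(k)=\E\big[Y^\bt(k)\mid S\subset\T\big].
\]
We call $\Phi^\bt_S$ the conditional profile. If $\bt$ is trivial, that is, a single node, then $Y^\bt=L_n$ and we drop the superscript.

Finally, let $U_1,U_2,\dots$ be independent uniform vertices, independent of $\T$. Let $S_j$ be the subtree of $\T$ spanned by $o,U_1,\dots,U_j$, and let $\gamma_j$ be the vertex set $S_j\setminus S_{j-1}$. Put $\mathcal F_j=\sigma(U_1,\dots,U_j,S_j)$. By Wilson's algorithm \cite{Wi}, given $\mathcal F_{j-1}$ the branch $\gamma_j$ is a loop-erased walk from a uniform vertex to $S_{j-1}$. The martingale we study is
\[
\Phi^\bt_{S_j}(k)=\E[Y^\bt(k)\mid\mathcal F_j].
\]

\subsection{Notations}

We always assume that $n$ is large. Constants $C,c>0$ may depend on $\theta$, $\eps$ and the pattern. Multiplicative constants may also depend on the order $p$ of a moment, but exponents never do. Paths are self-avoiding, and $\pi$ denotes the uniform distribution when it is used as a measure.

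Since $P$ is symmetric and positive semidefinite, transitivity gives $|p_t(x,y)-1/n|\le p_t(o,o)-1/n$. Put $s=\lceil(2\theta n)^{1/(2+\eps)}\rceil$. Then
\begin{equation}\label{mix}
s\le Cn^{1/2-\eps/6},\qquad \frac1{2n}\le p_t(x,y)\le\frac2n\quad(t\ge s).
\end{equation}
The trace of $P^s$ is at most $3/2$, so the spectral gap of $P$ is at least $1/(2s)\ge n^{-1/2}$. From \eqref{hyp} we also get
\begin{equation}\label{tail}
\sum_{t\ge b}(t+1)(1-q)^tp_t(o,o)\le Cb^{-\eps}+\frac1{nq^2}\qquad(b\ge1).
\end{equation}
Let $H(A)=\E_\pi\tau_A$. By \eqref{mix}, $\E_x\tau_A\le s+2H(A)$ for all $x$, and the Markov property yields
\begin{equation}\label{hit}
\max_x\E_x\tau_A^p\le C(s+H(A))^p.
\end{equation}
A set $A$ is \emph{large} if $H(A)\le K\sqrt n$. The constant $K\ge1$ will be fixed in Lemma~\ref{l:start}. A pair $(A,q)$ is \emph{tame} if $A$ is large or $q\ge n^{-1/2}$. In the second case none of our constants depend on $K$, and only this case is used in choosing $K$.

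\section{The conditional profile -- A priori bounds}\label{sec:3}

We begin with the bubble sum. Its use to control erased loops goes back to Hutchcroft \cite{Hu}; see also \cite{MNS}.

\begin{lem}\label{l:bubble}
If $(A,q)$ is tame and $q\le q'\le1/2$, then
\begin{equation}\label{bubble}
\sum_y\G_A^q(x,y)^2\le C,\qquad w_A^{q'}(\xi)\le w_A^q(\xi)\le \mathrm e^{Cq'|\xi|}\,w_A^{q'}(\xi).
\end{equation}
\end{lem}

\begin{proof}
The sum equals $\sum_t(t+1)(1-q)^t\PP_x(X_t=x,\,t<\tau_A)$. If $q\ge n^{-1/2}$, use \eqref{tail}. If $A$ is large, the terms with $t<s$ have a bounded sum by \eqref{hyp}. The other terms are at most $(t+1)\frac2n\PP_x(\tau_A>t-s)$, and \eqref{hit} applies.

Next, $(1-q)^t-(1-q')^t\le q't(1-q)^t$. Hence replacing $q$ by $q'$ lowers each Green's function in the product \eqref{weight} by at most $Cq'$. Each of them is at least $1$ unless $\xi$ meets $A$. This proves the second claim.
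\end{proof}

Let $a_A^q(x,m)=\sum_\xi W_A^q(\xi)$, the sum being over the $m$-step paths from $x$. We bound it for each single $m$ by a submultiplicativity argument of a kind familiar from self-avoiding walks \cite{MS}.

\begin{lem}\label{l:paths}
If $(A,q)$ is tame, then $a_A^q(x,m)\le C$. If $A$ is large, then also $a_A(x,m)\le C\sqrt n/(m+1)$.

If $q\ge n^{-1/2}$ and $f\ge0$ is an automorphism-invariant kernel, then for $0\le j\le m$,
\begin{equation}\label{diagram}
\sum_{\xi=(o,\xi_1,\dots,\xi_m)}W^q(\xi)\sum_{i=0}^jf(\xi_i,\xi_j)\le C\sum_z\G^q(o,z)f(o,z).
\end{equation}
\end{lem}

\begin{proof}
For $q>0$ put $c_m=a^q(o,m)$. By \eqref{mult}, monotonicity and transitivity, $c_m\le c_jc_{m-j}$. By \eqref{lerw}, $\sum_jc_j\le1/q$. Therefore
\[
\sqrt{c_m}\le\frac1{m+1}\sum_{j=0}^m\sqrt{c_jc_{m-j}}\le\frac1{q(m+1)}.
\]
So $a_A^q(x,m)\le1$ if $q\ge1/(m+1)$. For smaller $q$ and $m\ge1$, apply \eqref{bubble} with $q'=1/(m+1)$. This proves the first bound.

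If $A$ is large, it follows that $a_A(x,m)\le Ca_A(x,j)$ for $j\le m$. Moreover, $\sum_ja_A(x,j)\le C\sqrt n$ by \eqref{lerw} and \eqref{hit}. This gives the second bound.

For \eqref{diagram}, cut $\xi$ at $i$ and $j$. Its weight is at most the product of the weights of the three pieces. The outer pieces contribute bounded factors. For the middle piece, use transitivity and the fact that the paths of all lengths from $o$ to $z$ have total weight at most $\G^q(o,z)$.
\end{proof}

\begin{cor}\label{c:visits}
Let $q\ge n^{-1/2}$ and $V_m=\#\{t\le\zeta:Z_t=m\}$. Then $\E V_m^2\le C$.
\end{cor}

\begin{proof}
The expected number of $t\le\zeta$ with $\Lambda_t=\xi$ is $\G^q(o,o)W^q(\xi)$. Suppose that $\Lambda_t=\xi=(\xi_0,\dots,\xi_m)$ and that $Z_{t'}=m$ for some $t'\ge t$. Let $i$ be the least index with $\xi_i\in X[t,t']$, and let $t''$ be the last visit to $\xi_i$ in $[t,t']$. Then $X[t'',t']$ does not return to its starting point, and its loop erasure has $m-i$ steps. So the conditional expected number of such $t'\le\zeta$ is at most $\sum_i\G^q(\xi_m,\xi_i)a^q(o,m-i)$. Now apply Lemma~\ref{l:paths} with $f=\G^q$, and \eqref{bubble}.
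\end{proof}

To handle patterns, put $\psi^q(A,x)=\sum_\omega W_A^q(\omega)$, where $\omega$ runs through the embeddings of $\bt$ in $G$ that send the root to $x$. For trivial $\bt$ we have $\psi^q=1$.

\begin{lem}\label{l:psi}
If $(A,q)$ is tame, then $\psi^q(A,x)\le C$, and for every set $B$,
\[
0\le\psi^q(A,x)-\psi^q(A\cup B,x)\le C\,\PP_x(\tau_B\le\zeta).
\]
\end{lem}

\begin{proof}
There are at most $D^{|\bt|}$ embeddings, and the Green's functions in \eqref{weight} are bounded. Adding $B$ lowers the one at a vertex $y$ by at most $C\PP_y(\tau_B\le\zeta)$. For a node of $\bt$ of depth $i$, the factors $((1-q)/2D)^{|\bt|}$ of all embeddings that send it to $y$ add up to at most $(1-q)^ip_i(x,y)$. Finally, $\sum_y(1-q)^ip_i(x,y)\PP_y(\tau_B\le\zeta)\le\PP_x(\tau_B\le\zeta)$.
\end{proof}

Let $S\subset\T$ and let $\omega$ be an embedding counted by $Y^\bt(k)$. We call $y\in\omega\cap S$ an \emph{exit} of $\omega$ if none of its children in $\omega$ belongs to $S$. Every embedding has an exit.

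\begin{lem}\label{l:exit}
Let $S$ be large, with degrees at most $\Delta$, and let $y\in S$. Given $S\subset\T$, the expected number of embeddings with exit $y$ is at most $C\Delta^{|\bt|}$.
\end{lem}

\begin{proof}
If $\hgt(y)\le k$, the embedding is determined up to $y$, and the rest of it lies outside $S$. By \eqref{mtt}, \eqref{mult} and Lemma~\ref{l:psi}, the expectation is at most $Ca_S(y,k-\hgt(y))\le C$.

If $\hgt(y)>k$, the stem is determined. Embed the other $|\bt|$ nodes one at a time, parents first. Each goes either to one of at most $\Delta$ vertices of $S$, or to one of at most $D$ vertices outside $S$. In the second case the probability \eqref{mtt} acquires a factor of at most $C/D$. The total is at most $(\Delta+C)^{|\bt|}$.
\end{proof}

Now let $S\subset S'$ and $\gamma=S'\setminus S$. Let $I^+$ be the expected number of embeddings that meet $\gamma$, given $S'\subset\T$. By \eqref{mtt},
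\begin{equation}\label{gainloss}
\Phi^\bt_{S'}(k)-\Phi_S^\bt(k)=I^+-I^-,\qquad I^-=\sum_\omega\big(w_S(\omega\setminus S)-w_{S'}(\omega\setminus S)\big)\ge0.
\end{equation}
Here $\omega$ runs through the root-preserving embeddings of $\bt_k$ in $G$ for which $\omega\cup S$ is a tree.

\begin{prop}\label{p:lip}
If $S$ is large and the degrees of $S'$ are at most $\Delta$, then $I^\pm\le C\Delta^{|\bt|}|\gamma|$.
\end{prop}

\begin{proof}
An embedding that meets $\gamma$ has an exit from $S'$ in $\gamma$. So Lemma~\ref{l:exit} bounds $I^+$.

For $A\supset S$ and $y,z\notin A$ we have
\[
\frac{\G_{A\cup\{z\}}(y,y)}{\G_A(y,y)}=1-\frac{\G_A(y,z)^2}{\G_A(y,y)\G_A(z,z)}\ge1-\G_S(y,z)^2.
\]
Adding the vertices of $\gamma$ one at a time in \eqref{weight}, we obtain
\[
I^-\le\sum_{z\in\gamma}\sum_{y\notin S}\G_S(y,z)^2\sum_{\omega\ni y}w_S(\omega\setminus S).
\]
The last sum is the conditional expected number of embeddings through $y$. Condition further on the path in $\T$ from $y$ to $S$. Then $y$ is a leaf of the enlarged tree, hence an exit, and the sum is at most $C\Delta^{|\bt|}$ by Lemma~\ref{l:exit}. Now use \eqref{bubble}.
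\end{proof}

\section{The growth of the subtrees $S_j$}\label{sec:4}

In the next two lemmas $S$ is fixed, $X$ starts from $\pi$, and $\gamma$ is the set of vertices of $\Lambda_{\tau_S}$ outside $S$. Related capacity estimates appear in \cite{MNS,ANS}. We need versions that hold for every $S$ and give all moments.

\begin{lem}\label{l:start}
If $K$ is chosen sufficiently large, then for every $S$ we have $\big\||\gamma|\big\|_p\le C\sqrt n$, and $S\cup\gamma$ is large with probability at least $1/2$.
\end{lem}

\begin{proof}
For large $S$ both claims are clear from $|\gamma|\le\tau_S$ and \eqref{hit}. So let $H=H(S)>K\sqrt n$, and put $q=n^{-1/2}$. We first show that
\begin{equation}\label{rankone}
w_S(\xi)\le C\Big(1+\frac{|\xi|H}n\Big)w_S^q(\xi)\qquad(|\xi|\le\sqrt n).
\end{equation}
Let $\lambda_1\le\lambda_2\le\dots\le1$ be the eigenvalues of $I-P$ restricted to the complement of $S$, with orthonormal eigenvectors $\phi_i$. The eigenvalues of $\G_S^q$ are $(\lambda_i+q(1-\lambda_i))^{-1}\ge1$. Those of $\G_S-\G_S^q$ lie between $0$ and $\min(1/\lambda_i,q/\lambda_i^2)$. Write $\G_S-\G_S^q=E_1+E_2$, where $E_1$ is the rank one part belonging to $\lambda_1$.

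By interlacing, $\lambda_2\ge q$. Hence $E_2(y,y)\le4q\sum_z\G_S^q(y,z)^2\le Cq$. Since $H=n^{-1}\sum_{x,y}\G_S(x,y)\le1/\lambda_1$, we have $(1-\lambda_1)^s\ge1/2$, and so
\[
E_1(y,y)\le\frac{\phi_1(y)^2}{\lambda_1}\le2\sum_{t\ge s}\PP_y(X_t=y,\,t<\tau_S)\le\frac4n\E_y\tau_S\le\frac{CH}n.
\]
For symmetric matrices $M\ge I$ and $E\ge0$, the ratio $\det(M+E)/\det M$ is at most $\mathrm e^{\operatorname{tr}E}$. If $E$ has rank one, it is at most $1+\operatorname{tr}E$. Applied to the submatrices indexed by $\xi$, this proves \eqref{rankone}.

By \eqref{mix}, $\PP_x(\tau_S\le s+t)\ge\frac12\PP_\pi(\tau_S\le t)$ for all $x$. Thus $\PP_\pi(\tau_S\le t)\le2(s+t)/H$. By stationarity, $\PP_\pi(\tau_S=t)$ is nonincreasing in $t$. Consequently
\begin{equation}\label{rare}
\PP_\pi(\tau_S\le\zeta)\le\frac{C\sqrt n}H,\qquad \PP_x(\tau_S=2s)\le2\PP_\pi(\tau_S=s)\le\frac8H.
\end{equation}
Fix $0<\delta\le1/2$ and let $m=\lfloor\delta\sqrt n\rfloor$. A given value of $\Lambda_{\tau_S}$ has probability $w_S(\gamma)/n$. The probability that it occurs together with $\tau_S\le\zeta$ is $w_S^q(\gamma)/n$. Hence \eqref{rankone} and \eqref{rare} give
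\begin{equation}\label{short}
\PP(|\gamma|\le m+2s)\le C\Big(1+\frac{\delta H}{\sqrt n}\Big)\frac{\sqrt n}H\le C\Big(\delta+\frac1K\Big).
\end{equation}

We turn to longer branches. Let $\xi=(\xi_0,\dots,\xi_m)$ be a path outside $S$ and let $t\ge2s$. The probability that $\Lambda_{\tau_S}$ begins with $\xi$, and that $\tau_S$ comes exactly $t$ steps after the last visit to $\xi_m$, is
\[
\frac{2D}nw_S(\xi)\,\PP_{\xi_m}(X[1,t]\cap\xi=\emptyset,\ \tau_S=t)\le\frac{C}{n^{3/2}}W^q(\xi)\,\PP_{\xi_m}(X[1,t-2s]\cap\xi=\emptyset).
\]
Here we used \eqref{rankone} and \eqref{rare} again. On this event $|\gamma|\le m+t$ and $H(\gamma)\le H(\xi)$. Summing over $t$ by means of \eqref{hit}, we get
\begin{equation}\label{long}
\E\Big[\Big(\frac{|\gamma|}{\sqrt n}\Big)^p+\frac{H(\gamma)}{\sqrt n};\ |\gamma|>m+2s\Big]\le C\sum_{\xi=(o,\xi_1,\dots,\xi_m)}W^q(\xi)\Big(1+\frac{H(\xi)}{\sqrt n}\Big)^{p+2}.
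\end{equation}

To estimate the right-hand side, let $\nu$ be the uniform distribution on a set $A$ and let $f(x)=\E_x\tau_A$. Then $\langle f,(I-P)f\rangle=nH(A)$ and $\langle\pi-\nu,f\rangle=H(A)$. On vectors of sum zero we have $(I-P)^{-1}\le2\G^q$, because the spectral gap is at least $q$. The Cauchy--Schwarz inequality therefore gives
\[
H(A)\le\frac{2n}{|A|^2}\sum_{x,y\in A}\G^q(x,y).
\]
With \eqref{diagram} and Markov's inequality, the $m'$-step paths $\xi'$ from $o$ with $H(\xi')>u\sqrt n$ thus have total $W^q$-weight at most $C\sqrt n/(m'u)$. Cut $\xi$ into $N$ pieces of almost equal length. Since $H(\xi)\le H(\xi')$ for each piece $\xi'$, the paths with $H(\xi)>u\sqrt n$ have total weight at most $C_{N,\delta}u^{-N}$. As $N$ is arbitrary, \eqref{long} is bounded by a constant depending on $p$ and $\delta$, but not on $K$.

This proves the moment bound. Together with \eqref{short}, it also shows that $S\cup\gamma$ fails to be large with probability at most $C\delta+C_\delta/K$. Choose first $\delta$ and then $K$.
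\end{proof}

\begin{lem}\label{l:drift}
If $S$ is large, then $\E H(S\cup\gamma)\le H(S)-cH(S)^3/n$.
\end{lem}

\begin{proof}
Let $f(x)=\E_x\tau_S=\sum_y\G_S(x,y)$. In block notation,
\[
\G_S-\G_{S\cup\gamma}=\G_S(\cdot,\gamma)\,\G_S(\gamma,\gamma)^{-1}\,\G_S(\gamma,\cdot).
\]
Summing all entries and using the Cauchy--Schwarz inequality twice, we obtain
\[
n\,\E\big[H(S)-H(S\cup\gamma)\big]\ge\E\,\frac{\big(\sum_{x\in\gamma}f(x)\big)^2}{\sum_{x,y\in\gamma}\G_S(x,y)}\ge\frac{\big(\E\sum_{x\in\gamma}f(x)\big)^2}{\E\sum_{x,y\in\gamma}\G_S(x,y)},
\]
where $0/0=0$. Before $\tau_S$, the walk visits $x$ with probability at most $f(x)/n$. It visits $x$ and then $y$ with probability at most $f(x)\G_S(x,y)/n$. So the denominator is at most $CH(S)$ by \eqref{bubble}, and
\[
\E\sum_{x\in\gamma}f(x)\ge n\sum_x\PP(x\in\gamma)^2\ge(\E|\gamma|)^2.
\]
Finally, \eqref{bubble} says that $\E[(1-q)^{\tau_S}\mid\Lambda_{\tau_S}]\ge \mathrm e^{-Cq|\gamma|}$. Letting $q\to0$ gives $H(S)\le C\E|\gamma|$, and the claim follows.
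\end{proof}

\begin{prop}\label{p:growth}
Let $\sigma$ be the first $j$ for which $S_j$ is large, and let
\[
\kappa=\frac{\eps}{36},\qquad\Gamma=\sup_{j\ge1}\frac{j^{2\kappa}|\gamma_j|}{\sqrt n}.
\]
Then $\PP(\sigma>j)\le2^{-j}$, and $\|\Gamma\|_p\le C$ for every $p$.
\end{prop}

\begin{proof}
Lemma~\ref{l:start} gives the first claim, and also $\||\gamma_j|\|_p\le C\sqrt n$. As long as $i\ge\sigma$ and $H(S_i)>\delta\sqrt n$, Lemma~\ref{l:drift} shows that the next branch multiplies $H(S_i)$ by at most $1-c\delta^2$ in expectation. Hence
\[
\PP\big(H(S_{\sigma+j})>\delta\sqrt n\big)\le K\delta^{-1}(1-c\delta^2)^j.
\]
Taking $\delta=j^{-1/3}$, we see that $H(S_{2j})\le j^{-1/3}\sqrt n$ except with probability $C\exp(-cj^{1/3})$. Use \eqref{hit} on this event and the Cauchy--Schwarz inequality on its complement. This gives $\||\gamma_j|\|_p\le C(j^{-1/3}\sqrt n+s)$. By \eqref{mix}, it follows that
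\[
\big\||\gamma_j|\big\|_p\le Cj^{-3\kappa}\sqrt n
\]
for $j\le n^2$. The same bound holds for $j>n^2$, since then $\PP(\gamma_j\ne\emptyset)\le(1-1/n)^{j-1}\le C\mathrm e^{-\sqrt j}$. Thus $\E\Gamma^p\le C\sum_jj^{-\kappa p}$, which is finite for $p>1/\kappa$.
\end{proof}

\section{A renewal theorem for loop-erased walk}\label{sec:5}

We will show that the expected time which $Z_t$ spends at $m$ hardly depends on $m$ or on the beginning of the walk.

It is convenient to give the walk independent increments. Let $g_1,g_2,\dots$ be independent random automorphisms of $G$. With probability $1/2$ each, $g_i$ is uniform on the stabilizer of $o$, or uniform on the set of automorphisms that move $o$ to a neighbour. Then $X_t=g_1\cdots g_to$ is a lazy walk, and $g_i^{-1}$ has the same law as $g_i$. Given $X[0,t]$ with $t\ge1$, the product $g_1\cdots g_t$ is uniform among the automorphisms sending $o$ to $X_t$. A \emph{word} is a finite sequence of increments, and $Z(\sA)$ denotes the length of the loop erasure of the walk with word $\sA$.

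\subsection{Cut steps}

Step $i$ is a \emph{cut step} of $X[0,t]$ if $X[0,i-1]\cap X[i,t]=\emptyset$. Loops are erased separately on the two sides of a cut step. In particular, if the word $\sB$ contains a cut step of $\sA\sB\mathsf C$, then
\begin{equation}\label{add}
Z(\sA\sB\mathsf C)=Z(\sA\sB)+Z(\sB\mathsf C)-Z(\sB).
\end{equation}
The next lemma follows Lawler \cite{La} and Peres and Revelle \cite{PR}.

\begin{lem}\label{l:cut}
Let $1\le b\le n^{1/4}$. The middle step of $X[0,2b+1]$ is a cut step of this walk with probability at least $c$. Any given $b$ consecutive steps of $X[0,t]$ contain a cut step of $X[0,t]$, except with probability $C\delta_t$, where $\delta_t=b^{-\eps/2}+t^2/n$.
\end{lem}

\begin{proof}
Take independent walks $X,X'$ from $o$ with independent lifetimes $\zeta,\zeta'$, where $q=n^{-1/2}$. Let $i\le\zeta$ be the last time at which $X$ is on $X'[0,\zeta']$, say $X_i=X'_j$. Summing over $(i,j)$ gives
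\[
1\le\PP\big(X[1,\zeta]\cap X'[0,\zeta']=\emptyset\big)\sum_{i,j}(1-q)^{i+j}p_{i+j}(o,o).
\]
The sum is bounded by \eqref{tail}, and both lifetimes exceed $b+1$ with probability $1-o(1)$. By reversibility this proves the first claim.

For the second claim we may assume that $b$ is large. Choose $N=\lceil C\log b\rceil$ disjoint blocks of $2r+1$ steps among the given steps, with $r\ge cb/N$. By independence, except with probability $1/b$ the middle step of some block is a cut step of that block. If it is not a cut step of $X[0,t]$, it is contained in a loop of length greater than $r$. For $u\le s$ we have $p_u(o,o)\le Cu^{-2-\eps}$. So a loop of length between $r$ and $s$ contains one of the $N$ middle steps with probability at most $CNr^{-\eps}\le Cb^{-\eps/2}$. A loop of length at least $s$ occurs with probability at most $2t^2/n$.
\end{proof}

\subsection{Aperiodicity}

To reach single levels we must exclude any hidden period in the length of the loop erasure. The graph may have no short cycles, so we cannot rely on local detours. Instead we change a bounded part of the word and move the rest of the walk by an automorphism.

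\begin{lem}\label{l:switch}
There is an integer $N_0\le C$ with the following property. Let $\sA,\sU,\sB$ be independent random words of lengths $b,N_0,b$, where $b=\lfloor n^{1/8}\rfloor$. With probability at least $1/2$, the conditional law of $Z(\sA\sU\sB)$ given $\sA,\sB$ gives mass at least $c$ to each of two consecutive integers.
\end{lem}

\begin{proof}
It suffices to find events $\mathcal E_0,\mathcal E_1$, determined by $\sU$ and of probability at least $c$, and a function $z$ such that
\begin{equation}\label{switch}
\PP\big(Z(\sA\sU\sB)\ne z(\sA,\sB)+i\mid\mathcal E_i\big)\le1/8\qquad(i=0,1).
\end{equation}
Indeed, by Markov's inequality, with probability at least $1/2$ both failure probabilities given $\sA,\sB$ are then at most $1/2$.

\emph{Large degree.} Take $N_0=1$. Let $\mathcal E_1$ be the event that $\sU$ moves $o$, and let $\mathcal E_0$ be its complement. On $\mathcal E_i$ we have $Z(\sA\sU\sB)=Z(\sA)+Z(\sB)+i$, unless the walk has a nonconstant loop whose time interval contains $b$ or $b+1$. A given interval of length $u$ carries a nonconstant loop with probability at most $\min(1/D,p_u(o,o))$. So the exceptional probability is at most
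\[
\sum_{u\ge1}(u+2)\min(1/D,\theta u^{-2-\eps})+o(1).
\]
This is below $1/16$ if $D\ge D_0$, for a suitable constant $D_0$.

\emph{Bounded degree.} Let $D<D_0$, so that the diameter of $G$ tends to infinity. In this part, distances and geodesics refer to $G$. A ball of radius $r\le\sqrt n$ has at least $1/p_r(o,o)\ge cr^2$ vertices. At most $(2r+2N+1)D_0^{N+1}$ of them are within distance $N$ of a given geodesic. Hence:
\begin{itemize}
\item[($*$)] For all $m,N$ there is an $r(m,N)$ such that, given $m$ geodesics, every ball of radius $r(m,N)$ contains a vertex at distance more than $N$ from all of them.
\end{itemize}
A \emph{tripod} consists of three numbered geodesics of equal length, its legs, which start at a common centre and are otherwise disjoint. Tripods exist for every fixed leg length $N$. To see this, put $r=r(1,N)$ and take a geodesic of length $4r+2N$. Choose a vertex within distance $r$ of its midpoint and at distance more than $N$ from the geodesic. A shortest path from the geodesic to this vertex supplies the third leg.

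Fix a large integer $\varrho$, and let $r=r(3D_0,\varrho)$ and $N=r+\varrho+1$. Take a tripod with centre $o$ and leg length $N$, and place an automorphic image of it at each neighbour of $o$. By ($*$) there is a vertex $y$ at distance $\ell\le r$ from $o$ and at distance more than $\varrho$ from all these tripods. Fix a geodesic from $y$ to $o$, and let $x$ be its last vertex but one.

Follow this geodesic until it first meets the tripod at $o$, and then follow the leg down to $o$. The result is again a geodesic of length $\ell$, and it meets at least two of the legs only in $o$. In the same way, the tripod at $x$ gives a geodesic of length $\ell-1$ from $y$ to $x$ which leaves two legs of that tripod free. Some leg number is free in both cases. Append the leg with this number to each of the two geodesics.

We obtain self-avoiding paths $\eta_1$ and $\eta_0$ of lengths $\ell+N$ and $\ell+N-1$. Each consists of two geodesics. They have the same first $\varrho$ steps, the \emph{head}. Their last $\varrho$ steps, the \emph{tails}, are automorphic images of one geodesic $\chi$ ending in $o$. Every vertex of $\eta_i$ outside the head is at distance more than $\varrho$ from the first vertex. Since $N-r>\varrho$, every vertex outside the tail is at distance more than $\varrho$ from the last vertex.

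Move both paths by one automorphism so that they start at $o$, and let $N_0=\ell+N$. Let $\mathcal E_i$ be the event that $\sU$ traces $\eta_i$, with one initial lazy step if $i=0$, and that the product of $\sU$ maps $\chi$ onto the tail of $\eta_i$. The orbit of $\chi$ under the stabilizer of $o$ has at most $D^\varrho$ elements. Therefore $\PP(\mathcal E_i)\ge(2D)^{-N_0}D^{-\varrho}\ge c$.

Fix a value of $\sU$ in $\mathcal E_i$. Up to an automorphism, the reversed walk of $\sA$ and the walk of $\sB$ are independent lazy walks from the two ends of $\eta_i$. Suppose that they do not meet each other, that the first meets $\eta_i$ only in the head, and that the second meets it only in the tail. A ball of radius $t$ contains at most $2(2t+1)$ vertices of $\eta_i$. So this fails with probability at most
\[
C\sum_{\varrho<t\le2b}t\,p_t(o,o)\le C\varrho^{-\eps}+o(1)\le1/8,
\]
if $\varrho$ is large. When it holds, all steps between head and tail are cut steps. Then $Z(\sA\sU\sB)$ is the sum of three terms: the loop-erased length of $\sA$ followed by the head, the number $N_0-1+i-2\varrho$, and the loop-erased length of $\chi$ followed by $\sB$. The first and the last term depend only on $\sA$ and $\sB$. This proves \eqref{switch}.
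\end{proof}

\subsection{The time spent at a given length}

Let $2\le b\le n^{1/4}$ be an integer, let $b\le T\le\sqrt n$, and take $q=1/T$. Put $\mathcal H_b=\sigma(g_1,\dots,g_b)$ and
\[
\psi_t=\psi^q(\Lambda_t,X_t),\qquad V_m^\bt=\sum_{t\le\zeta}\one\{Z_t=m\}\,\psi_t,\qquad\vartheta=b^{-\eps/2}+\sqrt{\frac bT}+\frac T{\sqrt n}.
\]
We average over $m$ with the weights $\varphi_R(x)=2(R-x)_+/(R(R+1))$, $x\ge0$. For an integer $R\ge1$ they satisfy $\sum_{m\ge0}\varphi_R(m)=1$.

\begin{prop}\label{p:renewal}
\emph{(i)} If $b=\lfloor n^{1/8}\rfloor$ and $T=n^{1/4}$, then
\[
\sum_{m\ge0}\E\big|\E[V_m^\bt-V_{m+1}^\bt\mid\mathcal H_b]\big|\le CTn^{-c}.
\]

\emph{(ii)} If $\vartheta\le1/8$ and $R=\lceil T\vartheta^{1/3}\rceil$, then
\[
\E\Big|\sum_{m\ge0}\varphi_R(m)V_m^\bt-\frac\mu v\Big|\le C\vartheta^{1/3}.
\]
Here $v\in[c,1]$ depends only on $G$ and $b$. The number $\mu\in[0,C]$ depends only on $G,b,T,\bt$, and $\mu=1$ for trivial $\bt$.
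\end{prop}

\begin{proof}
We first localize $\psi_t$. For $t\ge b$ let $\tilde\psi_t=\psi^q(\LE(X[t-b,t]),X_t)$. This is a fixed function of $g_{t-b+1},\dots,g_t$. Let $\mu$ be its mean, and put $\tilde\psi_t=\mu$ for $t<b$. If $X[0,t]$ has a cut step in $(t-b,t-b/2]$, the two loop erasures differ only inside $X[0,t-b/2]$. Lemmas~\ref{l:psi} and~\ref{l:cut} therefore give, for $t\ge b$,
\[
\E|\psi_t-\tilde\psi_t|\le C\delta_t+C\sum_{b/2\le u\le t}\ \sum_{i\ge0}(1-q)^ip_{u+i}(o,o)\le C\Big(\delta_t+\frac{tT}n\Big).
\]
Consequently
\begin{equation}\label{local}
\sum_t(1-q)^t\,\E|\psi_t-\tilde\psi_t|\le CT\vartheta.
\end{equation}

(i) Let $N=\lfloor b^{\eps/4}\rfloor$ and $t\ge t_0=N(2b+N_0)$. Split the first $t_0$ increments as $\sA_1\sU_1\sB_1\cdots\sA_N\sU_N\sB_N$, with lengths as in Lemma~\ref{l:switch}. Let $\mathcal H$ be generated by all increments outside the $\sU_i$. It contains $\mathcal H_b$ and determines $\tilde\psi_t$. Except with probability $CN\delta_t$, every $\sA_i$ and every $\sB_i$ contains a cut step of $X[0,t]$. In that case repeated use of \eqref{add} shows that $Z_t$ equals
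\[
\tilde Z=\sum_{i=1}^NZ(\sA_i\sU_i\sB_i)+Z',
\]
where $Z'$ is $\mathcal H$-measurable.

Given $\mathcal H$, the $N$ summands are independent. Let $N'$ be the number of those that have the property in Lemma~\ref{l:switch}. It dominates a binomial variable with parameters $N$ and $1/2$. Each of these $N'$ summands is, with probability at least $2c$, a constant plus a fair coin toss. So the conditional law of $\tilde Z$ is a mixture of shifted symmetric binomial laws, and
\[
\sum_m\big|\PP(\tilde Z=m\mid\mathcal H)-\PP(\tilde Z=m+1\mid\mathcal H)\big|\le\frac C{\sqrt{1+N'}}.
\]
Together with \eqref{local}, this bounds the sum in (i) by
\[
Ct_0+CT\vartheta+C\sum_t(1-q)^t\big(N\delta_t+N^{-1/2}\big)\le CTn^{-c}.
\]

(ii) Let $v$ be the probability that the middle step of $X[0,2b+1]$ survives loop erasure. By Lemma~\ref{l:cut}, $v\ge c$. Suppose that $b<i\le t-b$ and that $X[0,t]$ has a cut step among the $b$ steps before step $i$ and among the $b$ steps after it. Then step $i$ survives in $X[0,t]$ if and only if it survives in $X[i-b-1,i+b]$. The indicators of the latter events have mean $v$ and range of dependence $2b$. Hence $\E|Z_t-vt|\le C(t\delta_t+\sqrt{tb}+b)$, and
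\begin{equation}\label{lln}
\sum_t(1-q)^t\,\E|Z_t-vt|\le CT^2\vartheta.
\end{equation}

The average in (ii) equals $\sum_{t\le\zeta}\varphi_R(Z_t)\psi_t$. The function $\varphi_R$ is bounded by $2/R$ and has Lipschitz constant at most $2/R^2$. By \eqref{local} and \eqref{lln}, replacing $\psi_t$ by $\tilde\psi_t$ and $Z_t$ by $vt$ causes an $L^1$ error of at most $C(T/R)^2\vartheta$. Dropping the condition $t\le\zeta$ then costs $C\PP(\zeta<R/v)\le CR/T$. Replacing $\tilde\psi_t$ by $\mu$ costs $C\sqrt{b/R}$, again by finite dependence. Finally, $\sum_t\varphi_R(vt)=1/v+O(1/R)$. All these errors are $O(\vartheta^{1/3})$.
\end{proof}

\section{The conditional profile -- Refined analysis}\label{sec:6}

Let $J\ge1$. We call $S$ \emph{$J$-regular} if it is large, has at most $J\sqrt n$ nodes, and has at most $J$ nodes in each level. In this section $S$ is $J$-regular, and we put
\[
\Omega=J^{|\bt|+2}\sqrt n.
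\]
Summing Lemma~\ref{l:exit} over the possible exits gives
\begin{equation}\label{crude}
\Phi_S^\bt(k)\le C\Omega\,\min\Big(1,\frac{k+1}{\sqrt n}\Big).
\end{equation}
The next lemma expresses the levels above level $k$ by a free random walk. The tree $S$ affects only the first $b$ steps of this walk.

\begin{lem}\label{l:dec}
Let $k\ge0$ and $b\ge2$. There is an $\mathcal H_b$-measurable random variable $F$, depending only on $S,k,b$, such that $0\le F\le CJ\sqrt n$ and, for $b\le m\le T\le\sqrt n$ and $q=1/T$,
\[
\big|\Phi_S^\bt(k+m)-\E[FV_m^\bt]\big|\le C\Omega\Big(\frac mT+b^{-\eps/2}+\Big(\frac{T+s}{\sqrt n}\Big)^{1/4}\Big).
\]
\end{lem}

\begin{proof}
Let $\mathcal P_k$ be the set of paths $\eta$ that start at some $x\in S$, make $k-\hgt(x)\ge1$ steps, and do not return to $S$. Denote the endpoint of $\eta$ by $z_\eta$. By Lemma~\ref{l:paths},
\begin{equation}\label{mass}
\sum_{\eta\in\mathcal P_k}W_S(\eta)\le CJ\sqrt n,\qquad\sum_{\eta\in\mathcal P_k}W_S(\eta)\,|S\cup\eta|\le CJ^2n.
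\end{equation}
Choose automorphisms $f_\eta$ with $f_\eta o=z_\eta$, and define
\[
F=\sum_{\eta\in\mathcal P_k}W_S(\eta)\,\one\{f_\eta X[1,b]\cap(S\cup\eta)=\emptyset\}.
\]
Put $M=\lceil T\rceil+s$. We may assume $M\le\sqrt n$, since otherwise the claim follows from \eqref{crude} and Corollary~\ref{c:visits}.

An embedding of $\bt_{k+m}$ whose node in level $k$ lies in $S$ has an exit in one of the levels $k,\dots,k+m+|\bt|$. By Lemma~\ref{l:exit}, such embeddings contribute at most $C\Omega m/\sqrt n$ to $\Phi^\bt_S(k+m)$. The other embeddings contribute
\[
\sum_{\eta\in\mathcal P_k}W_S(\eta)\sum_\omega W_{S\cup\eta}(\omega),
\]
where $\omega$ runs through the embeddings of $\bt_m$ rooted at $z_\eta$. By \eqref{bubble}, replacing $W_{S\cup\eta}$ by $W^q_{S\cup\eta}$ causes a relative error $O(m/T)$. With $A=S\cup\eta$, formulas \eqref{mult} and \eqref{lerw} give
\[
\sum_\omega W_A^q(\omega)=\E_{z_\eta}\sum_{t\le\zeta}\one\{X[1,t]\cap A=\emptyset,\ Z_t=m\}\,\psi^q(A\cup\Lambda_t,X_t).
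\]
Only times $t\ge m\ge b$ occur here. By Lemma~\ref{l:psi} and the Markov property, this differs from $\E_{z_\eta}[\one\{X[1,b]\cap A=\emptyset\}V_m^\bt]$ by at most
\[
C\,\E_{z_\eta}\big[V_m\one\{X[b,\zeta]\cap A\ne\emptyset\}\big]\le C\sqrt{r(\eta)},\qquad r(\eta)=\PP_{z_\eta}(X[b,\zeta]\cap A\ne\emptyset),
\]
where we used Corollary~\ref{c:visits}. By \eqref{mass} and the Cauchy--Schwarz inequality, it remains to show that
\begin{equation}\label{return}
\sum_{\eta\in\mathcal P_k}W_S(\eta)\,r(\eta)\le CJ^{3/2}\sqrt n\Big(b^{-\eps}+\Big(\frac M{\sqrt n}\Big)^{1/2}\Big).
\end{equation}

We may replace $\zeta$ by the stochastically longer lifetime $\zeta'$ with parameter $q'=1/M$. The paths with at most $M$ steps start from at most $JM$ vertices, so their total weight is at most $CJM$. Every other $\eta$ consists of some $\eta'\in\mathcal P_{k-M}$ followed by an $M$-step path $\xi$. By \eqref{bubble} we have $W_S(\eta)\le CW_S(\eta')W^{q'}(\xi)$. Fix $\eta'$ and sum over $\xi$.

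For returns to $\xi$, apply \eqref{diagram} with $f=\sum_{t\ge b}(1-q')^tp_t$, and then \eqref{tail}. This gives
\[
\sum_\xi W^{q'}(\xi)\,\PP_{\xi_M}(X[b,\zeta']\cap\xi\ne\emptyset)\le C\Big(b^{-\eps}+\frac{M^2}n\Big).
\]
For visits to $A'=S\cup\eta'$, use \eqref{lerw}, Corollary~\ref{c:visits}, and \eqref{mix} with $M\ge s$. This gives
\[
\sum_\xi W^{q'}(\xi)\,\PP_{\xi_M}(\tau_{A'}\le\zeta')\le\E_{z_{\eta'}}\big[V_M\one\{X[M,\zeta']\cap A'\ne\emptyset\}\big]\le C\Big(\frac{|A'|M}n\Big)^{1/2},
\]
where $V_M$ refers to the lifetime $\zeta'$. Now sum over $\eta'$, using both bounds in \eqref{mass} and the Cauchy--Schwarz inequality. The result is \eqref{return}.
\end{proof}

\begin{prop}\label{p:reg}
There are numbers $\mu_n(\bt)\in[0,C]$ such that for all $J$-regular $S$ and all $k\ge0$, $h\ge1$,
\begin{align}
|\Phi_S^\bt(k)-\mu_n(\bt)\Phi_S(k)|&\le C\Omega n^{-c},\label{reg1}\\
|\Phi_S(k+h)-\Phi_S(k)|&\le CJ^2\sqrt n\,(h/\sqrt n)^c.\label{reg2}
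\end{align}
\end{prop}

\begin{proof}
We first compare adjacent levels. Take $b$, $T$ and $c$ from Proposition~\ref{p:renewal}(i), where we may assume $c\le1/8$. By the pigeonhole principle there is an integer $m$ between $Tn^{-c/2}$ and $2Tn^{-c/2}$ with
\[
\E\big|\E[V_m^\bt-V_{m+1}^\bt\mid\mathcal H_b]\big|\le Cn^{-c/2}.
\]
For $k\ge m$, apply Lemma~\ref{l:dec} at level $k-m$, once with $m$ and once with $m+1$. For $k<m$, use \eqref{crude}. In both cases we obtain
\begin{equation}\label{onestep}
|\Phi_S^\bt(k+1)-\Phi_S^\bt(k)|\le C\Omega n^{-c_1}.
\end{equation}
We choose $c_1\in(0,1/4]$ so that this holds both for $\bt$ and for the trivial tree.

Now take instead $b=\lfloor n^{c_1/4}\rfloor$. Fix $k$, and let $F$ be the variable of Lemma~\ref{l:dec}. Let $b^2\le T\le\sqrt n$ be such that $\vartheta\le1/8$, and let $R=\lceil T\vartheta^{1/3}\rceil$. Then $R\le T$ and $\vartheta\le Cn^{-c}+T/\sqrt n$. Average Lemma~\ref{l:dec} over $m$ with the weights $\varphi_R(m)$. The terms with $m<b$ have total weight $O(b/R)=O(\vartheta)$. By Proposition~\ref{p:renewal}(ii),
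\begin{equation}\label{average}
\Big|\sum_m\varphi_R(m)\Phi_S^\bt(k+m)-\frac\mu v\,\E F\Big|\le C\Omega\Big(n^{-c}+\Big(\frac T{\sqrt n}\Big)^{1/4}\Big).
\end{equation}
The point is that $\E F/v$ depends neither on $T$ nor on $\bt$.

Take $T=b^2$, and let $\mu_n(\bt)$ be the corresponding value of $\mu$. By \eqref{onestep}, the average in \eqref{average} is within $C\Omega n^{-c_1/2}$ of $\Phi_S^\bt(k)$. Hence
\begin{equation}\label{point}
\Phi_S^\bt(k)=\mu_n(\bt)\,\E F/v+O(\Omega n^{-c}).
\end{equation}
Comparing this with the same formula for the trivial tree proves \eqref{reg1}.

For \eqref{reg2} let $\bt$ be trivial. By \eqref{crude} we may assume that $u=h/\sqrt n$ is below a small constant. Take $T=\sqrt{un}$, so that $T\ge n^{1/4}\ge b^2$. By \eqref{average} and \eqref{point}, for every $k$,
\[
\Phi_S(k)=\sum_m\varphi_R(m)\Phi_S(k+m)+O\big(\Omega(n^{-c}+u^{1/8})\big).
\]
By \eqref{crude}, replacing $k$ by $k+h$ changes the sum by at most $C\Omega h/R$. Since $\vartheta\ge u^{1/2}$, we have $h/R\le u^{1/3}$. Finally, $n^{-c}\le u^{2c}$.
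\end{proof}

\section{Tightness}\label{sec:7}

We now show that a level size is close to its conditional expectation once a few branches are known. For an integer $J\ge1$ put $\sigma_J=\max(\sigma,J)$. By Proposition~\ref{p:growth},
\begin{equation}\label{Jstar}
S_{\sigma_J}\text{ is $J^*$-regular, where }J^*=\sigma_J(1+\Gamma)\text{ and }\|J^*\|_p\le CJ\text{ for all }p.
\end{equation}
From now on $\Delta$ denotes the maximal degree of $\T$.

\begin{lem}\label{l:mart}
For $p\ge2$ and all $k$ and $J$,
\[
\big\|Y^\bt(k)-\Phi^\bt_{S_{\sigma_J}}(k)\big\|_p^2\le C\sqrt n\,J^{-\kappa}\,\big\|\Delta^{|\bt|}\big\|_{2p}\,\|Y^\bt(k)\|_p.
\]
\end{lem}

\begin{proof}
Write $Y=Y^\bt(k)$ and $M_j=\E[Y\mid\mathcal F_j]$, so that $M_j\to Y$. As in \eqref{gainloss}, $M_j-M_{j-1}=I_j^+-I_j^-$. Here $I_j^+=\E[x_j\mid\mathcal F_j]$, where $x_j$ is the number of embeddings that meet $\gamma_j$. We claim that
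\begin{equation}\label{records}
\Big\|\sum_{j\ge1}j^{-\kappa}(I_j^++I_j^-)\Big\|_p\le C\|Y\|_p.
\end{equation}

Condition on $\T$ and fix a node $y$. The heights of the last common ancestors of $y$ and $U_j$ are independent and identically distributed. The branch $\gamma_j$ meets the path from $o$ to $y$ only if $j$ is a strict record of this sequence. If ties are broken at random, the records occur independently, with probabilities $1/j$. Hence the sum of $j^{-\kappa}$ over the branches that meet this path has an exponential moment of at most $\exp(2\sum_jj^{-1-\kappa})$. Every embedding is covered by $|\bt|+1$ such paths. Minkowski's inequality, applied conditionally on $\T$, gives $\|\sum_jj^{-\kappa}x_j\|_p\le C\|Y\|_p$.

For nonnegative variables $y_j$, the dual form of Doob's inequality \cite{Bu} states that $\|\sum_j\E[y_j\mid\mathcal F_j]\|_p\le C\|\sum_jy_j\|_p$. So $\|\sum_jj^{-\kappa}I_j^+\|_p\le C\|Y\|_p$. Since $M_j\ge0$ and the weights $j^{-\kappa}$ decrease, summation by parts gives
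\[
\sum_{j\ge1}j^{-\kappa}(I_j^--I_j^+)=\sum_{j\ge1}j^{-\kappa}(M_{j-1}-M_j)\le M_0=\E Y.
\]
This proves \eqref{records}.

For $j>\sigma_J$, Proposition~\ref{p:lip} and the definition of $\Gamma$ show that
\[
(M_j-M_{j-1})^2\le C\Delta^{|\bt|}|\gamma_j|\,(I_j^++I_j^-)\le C\Delta^{|\bt|}\Gamma\sqrt n\,J^{-\kappa}\cdot j^{-\kappa}(I_j^++I_j^-).
\]
By Burkholder's inequality \cite{Bu}, $\|Y-M_{\sigma_J}\|_p^2\le C\|\sum_{j>\sigma_J}(M_j-M_{j-1})^2\|_{p/2}$. The lemma now follows from H\"older's inequality, Proposition~\ref{p:growth} and \eqref{records}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $\bt$ be trivial and $p\ge2$. Lemma~\ref{l:mart} with $J=1$, together with \eqref{crude} and \eqref{Jstar}, gives
\[
\|L_n(k)\|_p\le C\sqrt n+C\big(\sqrt n\,\|L_n(k)\|_p\big)^{1/2}.
\]
Thus $\|L_n(k)\|_p\le C\sqrt n$, which also settles the case $h\ge\sqrt n$. For $1\le h<\sqrt n$, Lemma~\ref{l:mart}, \eqref{reg2} and \eqref{Jstar} give
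\[
\|L_n(k+h)-L_n(k)\|_p\le C\sqrt n\big(J^{-\kappa/2}+J^2(h/\sqrt n)^c\big).
\]
Choose $J=\lceil(\sqrt n/h)^{c/4}\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We may assume $\alpha\le1$. Theorem~\ref{thm:3} then gives $\|l_n(t)-l_n(t')\|_p\le C|t-t'|^\alpha$ for all real $t,t'\ge0$. Let $Q_i$ be the H\"older seminorm of order $\alpha/2$ of $l_n$ on $[i,i+1]$. By Kolmogorov's criterion, $\|Q_i\|_p\le C$, uniformly in $i$ and $n$.

Let $m_i=\int_i^{i+1}l_n(t)\,dt\le1$. Since $\hgt(U_1)=|\gamma_1|$, we have $\E m_i\le\PP(|\gamma_1|\ge i\beta_n\sqrt n-1)$. By Lemma~\ref{l:start}, this decays faster than any power of $i$, uniformly in $n$. Averaging $l_n$ over an interval of length $\sqrt{m_i}$ shows that
\[
\sup_{[i,i+1]}l_n\le m_i^{1/2}+Q_im_i^{\alpha/4}.
\]
Hence $\|\sup_{[i,i+1]}l_n\|_p\le C(i+1)^{-2}$. This proves the moment bound. Together with the bound for $Q_i$, it also proves tightness in $C_0[0,\infty)$.

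The Prokhorov distance between $l_n(t)\,dt$ and $n^{-1}\sum_v\delta_{\hgt(v)/(\beta_n\sqrt n)}$ tends to zero. The latter measure is a continuous function of the rescaled rooted measured tree. By Theorem~A, in every joint subsequential limit the limit of $l_n$ is therefore a continuous density of the occupation measure of $2e$. The only such density is $\frac12l(t/2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
The variable $\frac12\max l$ has the same law as $\max e$ \cite{BY}, and $\E\max e=\sqrt{\pi/2}$. This gives (a).

By Wilson's algorithm, $\PP(\mathcal L_n=k)=\E L_n(k)/n$. By Theorem~\ref{thm:1}, Skorokhod's representation and uniform integrability, $\E l_n(t)$ converges uniformly to $\E\frac12l(t/2)$. This is the density $t\mathrm e^{-t^2/2}$ of the height of a random point of the continuum tree \cite{Al}, and (b) follows.
\end{proof}

\section{Patterns and the Joint Distribution of Two Degrees}\label{sec:8}

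We use one more standard fact \cite[Chapter 4]{LP}: the probability that given distinct edges all belong to $\T$ is at most the product of their individual probabilities. By transitivity, every vertex has expected degree less than $2$ in $\T$. Let $e_n(\bt)$ be the expected number of embeddings of $\bt$ in $\T$ that send the root to a fixed vertex. It follows that
\begin{equation}\label{negcor}
e_n(\bt)\le2^{|\bt|},\qquad\PP(\Delta\ge d)\le\frac{n2^d}{d!},\qquad\|\Delta\|_p\le C\log n.
\end{equation}
Let $\hat Y^\bt(k)$ be the number of all embeddings of $\bt$ in $\T$ that send the root into level $k$. These embeddings may also run towards $o$.

\begin{prop}\label{p:emb}
For every $\bt$ there is a $c>0$ such that for all $p<\infty$,
\[
\Big\|\max_k\big|\hat Y^\bt(k)-e_n(\bt)L_n(k)\big|\Big\|_p\le Cn^{1/2-c}.
\]
\end{prop}

\begin{proof}
We have $Y^\bt(k)\le\Delta^{|\bt|}L_n(k)$. Combining Lemma~\ref{l:mart}, Theorem~\ref{thm:3}, \eqref{reg1}, \eqref{Jstar} and \eqref{negcor}, we get
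\[
\|Y^\bt(k)-\mu_n(\bt)L_n(k)\|_p\le C\sqrt n\big((\log n)^{|\bt|}J^{-\kappa/2}+J^{|\bt|+2}n^{-c}\big).
\]
If $J$ is a small power of $n$, this is $O(n^{1/2-c})$ with a new $c$. By Theorem~\ref{thm:3}, a bound of the same form holds for $\|L_n(k+1)-L_n(k)\|_p$. There are at most $n$ levels, and $p$ is arbitrary. So, after halving $c$, both bounds remain true with the maximum over $k$ inside the norm.

An embedding of $\bt$ has a unique node $a$ whose image is closest to $o$. Let $\bt(a)$ be $\bt$ rerooted at $a$, and let $|a|$ be the depth of $a$ in $\bt$. Then
\[
\hat Y^\bt(k)=\sum_{a\in\bt}Y^{\bt(a)}(k-|a|),
\]
where terms with a negative argument vanish. This proves the proposition with $\nu=\sum_a\mu_n(\bt(a))$ in place of $e_n(\bt)$.

It remains to compare the two constants. The sum $\sum_k(\hat Y^\bt(k)-\nu L_n(k))$ has expectation $n(e_n(\bt)-\nu)$. It has at most $1+\max_v\hgt(v)$ nonzero terms, and $\E\max_v\hgt(v)^p\le n\E|\gamma_1|^p\le Cn^{1+p/2}$. Taking $p$ large, we find $|e_n(\bt)-\nu|\le Cn^{-c}$. Since $\|\max_kL_n(k)\|_p\le C\sqrt n$, the proof is complete.
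\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $\iota$ be an embedding of $\bt$ in $\T$ with root $v$. Let $x(\iota)$ be the number of edges of $\T$ outside its image that are incident with the image of a node of depth less than $r$. The number of such $\iota$ with $x(\iota)=0$ is $|\operatorname{Aut}\bt|$ if the ball of radius $r$ around $v$ is isomorphic to $\bt$, and it is zero otherwise. By Bonferroni's inequalities,
\begin{equation}\label{bonf}
\Big|\one\{x=0\}-\sum_{i<j}(-1)^i\binom xi\Big|\le\binom xj.
\end{equation}

Let $B_i(k)$ be the sum of $\binom{x(\iota)}i$ over all embeddings with root in level $k$. Let $b_i$ be the expectation of the same sum over the embeddings with a fixed root. Then $i!\,B_i(k)=\sum_{\bt'}\hat Y^{\bt'}(k)$, where $\bt'$ runs through the at most $(|\bt|+1)^i$ ways of attaching $i$ numbered leaves to nodes of $\bt$ of depth less than $r$. By Proposition~\ref{p:emb} and \eqref{negcor}, for each fixed $i$,
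\[
\Big\|\max_k|B_i(k)-b_iL_n(k)|\Big\|_p=O(n^{1/2-c_i}),\qquad b_i\le\frac{2^{|\bt|}(2|\bt|+2)^i}{i!},
\]
with $c_i>0$. Apply \eqref{bonf} once to level $k$ and once to the expectation at a fixed root. For fixed $j$ this gives
\[
\Big\|\max_k\big|L_n^{(r,\bt)}(k)-\pi_n(r,\bt)L_n(k)\big|\Big\|_p\le2b_j\Big\|\max_kL_n(k)\Big\|_p+O(n^{1/2-c}),
\]
where $c$ and the implied constant depend on $j$. Let first $n\to\infty$ and then $j\to\infty$. If $D_n$ is bounded, then $b_j=0$ for some fixed $j$, and we obtain the polynomial rate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
By Theorems~\ref{thm:1} and~\ref{thm:2}, the covariance equals
\[
\pi_n(d_1)\pi_n(d_2)\beta_n^{-2}\operatorname{Var}\big(\tfrac12l(t/2)\big)\,n+o(n),
\]
and this includes the case $d_1=d_2$. In the continuum tree, the root and two random points span three edges. Their lengths have joint density $u\mathrm e^{-u^2/2}$, where $u$ is the total length \cite{Al}. Therefore
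\[
\E\big(\tfrac12l(t/2)\big)^2=\int_0^t(2t-a)\,\mathrm e^{-(2t-a)^2/2}\,da=\mathrm e^{-t^2/2}-\mathrm e^{-2t^2}.
\]
Subtracting the squared mean $t^2\mathrm e^{-t^2}$ gives the stated formula. The variance is positive for $t>0$, because $\mathrm e^{x/2}-\mathrm e^{-x}-x$ vanishes at $x=0$ and has a positive derivative. The assertion on the correlation follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} D. Aldous, The continuum random tree II: an overview, in: \emph{Stochastic Analysis (Durham, 1990)}, Cambridge Univ. Press, 1991, 23--70.

\bibitem{ANS} E. Archer, A. Nachmias and M. Shalev, The GHP scaling limit of uniform spanning trees in high dimensions, \emph{Comm. Math. Phys.} 405 (2024); arXiv:2112.01203.

\bibitem{BK} I. Benjamini and G. Kozma, Loop-erased random walk on a torus in dimensions 4 and above, \emph{Comm. Math. Phys.} 259 (2005), 257--286.

\bibitem{BY} P. Biane and M. Yor, Valeurs principales associ\'ees aux temps locaux browniens, \emph{Bull. Sci. Math.} 111 (1987), 23--101.

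\bibitem{Bu} D. L. Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} 1 (1973), 19--42.

\bibitem{CDKK} F. Chyzak, M. Drmota, T. Klausner and G. Kok, The distribution of patterns in random trees, \emph{Combin. Probab. Comput.} 17 (2008), 21--59.

\bibitem{Dr} M. Drmota, On nodes of given degree in random trees, in: \emph{Probabilistic Methods in Discrete Mathematics (Petrozavodsk, 1996)}, VSP, 1997.

\bibitem{DG97} M. Drmota and B. Gittenberger, On the profile of random trees, \emph{Random Structures Algorithms} 10 (1997), 421--451.

\bibitem{DG04} M. Drmota and B. Gittenberger, The width of Galton--Watson trees conditioned by the size, \emph{Discrete Math. Theor. Comput. Sci.} 6 (2004), 387--400.

\bibitem{DG10} M. Drmota and B. Gittenberger, The shape of unlabeled rooted random trees, \emph{European J. Combin.} 31 (2010), 2028--2063.

\bibitem{GK} B. Gittenberger and V. Kraus, The degree profile of P\'olya trees, arXiv:1104.4271.

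\bibitem{Hu} T. Hutchcroft, Universality of high-dimensional spanning forests and sandpiles, \emph{Probab. Theory Related Fields} 176 (2020), 533--597.

\bibitem{Ke} G. Kersting, On the height profile of a conditioned Galton--Watson tree, arXiv:1101.3656.

\bibitem{La} G. F. Lawler, \emph{Intersections of Random Walks}, Birkh\"auser, 1991.

\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge Univ. Press, 2010.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge Univ. Press, 2016.

\bibitem{MS} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, 1993.

\bibitem{MNS} P. Michaeli, A. Nachmias and M. Shalev, The diameter of uniform spanning trees in high dimensions, \emph{Probab. Theory Related Fields} 179 (2021), 261--294.

\bibitem{MP} B. Morris and Y. Peres, Evolving sets, mixing and heat kernel bounds, \emph{Probab. Theory Related Fields} 133 (2005), 245--266.

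\bibitem{NP} A. Nachmias and Y. Peres, The local limit of uniform spanning trees, \emph{Probab. Theory Related Fields} 182 (2022); arXiv:2011.08833.

\bibitem{PR} Y. Peres and D. Revelle, Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs, arXiv:math/0410430.

\bibitem{Pi} J. Pitman, The SDE solved by local times of a Brownian excursion or bridge derived from the height profile of a random tree or forest, \emph{Ann. Probab.} 27 (1999), 261--283.

\bibitem{St} V. E. Stepanov, On the distribution of the number of vertices in strata of a random tree, \emph{Theory Probab. Appl.} 14 (1969), 65--78.

\bibitem{TT} R. Tessera and M. Tointon, Sharp relations between volume growth, isoperimetry and escape probability in vertex-transitive graphs, arXiv:2001.01467.

\bibitem{Wi} D. B. Wilson, Generating random spanning trees more quickly than the cover time, in: \emph{Proc. 28th ACM Symposium on Theory of Computing}, 1996, 296--303.

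\end{thebibliography}

\end{document}
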